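\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\ep{\epsilon}
\def\th{\theta}
\def\om{\omega}
\def\vf{\varphi}
\def\La{\Lambda}
\def\De{\Delta}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\T{{\bf T}}
\def\one{{\bf 1}}
\def\cA{{\mathcal A}}
\def\cS{{\mathcal S}}
\def\cN{{\mathcal N}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\Proof{\noindent{\bf Proof}\quad}
\def\qed{\hfill$\square$\medskip}

\title{Asymptotic expansions for local functions of weakly interacting fields and the universality of $\Phi^4_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ solve
\[
du=\bigl(\De u-\ep F(u)+\ep^2C_\ep u\bigr)\,dt+dW
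\]
on the three dimensional discrete torus of side $1/\ep$, where $F(u)(x)$ is an odd, reflection invariant function of finitely many values of $u$ near $x$. Assume only that $F$ is Borel measurable with polynomial growth and that its third Hermite coefficient $a$, with respect to the free field, is positive. Then, for suitable constants $C_\ep$, the field $\phi_\ep(t,x)=\ep^{-1/2}u(t/\ep^2,x/\ep)$ converges to the dynamical $\Phi^4_3$ model $\Phi$ with coupling constant $a$. The dynamics need not be reversible or monotone, and $F$ need not be continuous. Moreover, for every odd Borel function $f$ of the same kind,
\[
f(u)=\ep^{1/2}k_\ep\,\phi_\ep+\ep^{3/2}a_3(f)\,[\Phi^3]+o(\ep^{3/2})
\]
as a space--time distribution. Here $k_\ep$ is a constant, $a_3(f)$ is the third Hermite coefficient of $f$ and $[\Phi^3]$ is the renormalized cube. This is an interacting version of the Wick power expansion of Marcus and Rosen.
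\end{abstract}

\section{Introduction}

Let $N$ be an odd integer, $\ep=1/N$ and $\La=(\Z/N\Z)^3$. Fix a cube $Q\subset\Z^3$, centered at the origin, of side at least 3. For $u:\La\to\R$ let $u_{x+Q}=(u(x+y))_{y\in Q}$. A {\em local function} is a Borel function $f:\R^Q\to\R$ of at most polynomial growth. We write $f(u)(x)=f(u_{x+Q})$.

We study the system
\begin{equation}\label{model}
du_t=\bigl(\De u_t-\ep F(u_t)+\ep^2C_\ep u_t\bigr)\,dt+dW_t .
\end{equation}
Here $F$ is a local function, $\De u(x)=\sum_{|e|=1}(u(x+e)-u(x))$, and $\{W(x),x\in\La\}$ are independent standard Brownian motions. By \cite{Ver} there is a unique strong solution up to the time of explosion.

Let $\Psi$ be the free field, that is, the mean zero Gaussian field on $\Z^3$ with covariance $\frac12(-\De)^{-1}$, and let $\nu=E\Psi(0)^2$. For a local function $f$ the average $f_\infty(\vf)=Ef(\vf+\Psi_Q)$ is smooth in $\vf\in\R^Q$. With $\one$ denoting the constant function, set
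\begin{equation}\label{coef}
a_j(f)=\frac1{j!}\frac{d^j}{dp^j}f_\infty(p\one)\Big|_{p=0},\qquad
d(f)=\sum_{y\in Q}y\,\frac{\partial f_\infty}{\partial\vf(y)}(0).
\end{equation}
When $f$ depends on one site, the $a_j(f)$ are its Hermite coefficients, suitably normalized. Our conditions on $F$ are
\begin{align}
&F(-\vf)=-F(\vf);\label{odd}\\
&d(F)=0;\label{drift}\\
&a:=a_3(F)>0.\label{pos}
\end{align}
Condition (\ref{drift}) is automatic when $F$ is invariant under the reflection $y\mapsto-y$ of $Q$. We consider the rescaled field
\begin{equation}\label{resc}
\phi_\ep(t,x)=\ep^{-1/2}u_{t/\ep^2}(x/\ep),\qquad x\in\ep\La\subset\T^3=(\R/\Z)^3 .
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Let $F$ be a local function that satisfies (\ref{odd})--(\ref{pos}). There is a bounded sequence $c_\ep$, depending only on $F$, such that the following holds with
\begin{equation}\label{Cep}
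C_\ep=\ep^{-1}a_1(F)+m_\ep-c_\ep .
\end{equation}
For all admissible initial data and all $T<\infty$, the probability that $\phi_\ep$ explodes before time $T$ tends to zero, and $\phi_\ep$ converges on $[0,T]$ to the solution $\Phi$ of the $\Phi^4_3$ equation
\begin{equation}\label{phi4}
\partial_t\Phi=\De\Phi-a[\Phi^3]+\xi .
\end{equation}
\end{theorem}

We now explain the terms in this statement. The process $\xi$ is space--time white noise on $\R_+\times\T^3$. Let $\xi_\ep$ be its projection on the spatial frequencies $|k|_\infty<N/2$. We realize the Brownian motions as $W_t(x)=\ep^{5/2}\int_0^t\xi_\ep(\ep^2s,\ep x)\,ds$.

For functions on $\ep\La$ let $\De_\ep$ be the rescaled Laplacian, and set
\[
\langle\phi,\psi\rangle_\ep=\ep^3\sum_x\phi(x)\psi(x),\qquad
\|\phi\|_{\ep,z}=\sup_{0\le s\le1}(s+\ep^2)^{z/2}\|e^{s\De_\ep}\phi\|_\infty .
\]
The latter is a lattice version of the norm of $C^{-z}(\T^3)$. We say that $\phi_\ep$ {\em converges on $[0,T]$} to $\Phi$ if, for all $z>1/2$ and $\psi\in C^\infty(\T^3)$,
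\begin{align}
&\sup_{t\le T}\|\phi_\ep(t)\|_{\ep,z}\quad\mbox{is bounded in probability as }\ep\to0;\label{conv1}\\
&\sup_{t\le T}\bigl|\langle\phi_\ep(t),\psi\rangle_\ep-\langle\Phi(t),\psi\rangle\bigr|\to0\quad\mbox{in probability}.\label{conv2}
\end{align}
The initial data are {\em admissible} if they are deterministic and satisfy (\ref{conv1}) and (\ref{conv2}) at $t=0$, for some distribution $\Phi(0)$.

The constants $m_\ep$ and the process $\Phi$ are those of the cubic model. Let
\begin{equation}
H(p)=p^3-3\nu p,
\end{equation}
regarded as a local function of $p=\vf(0)$.

\begin{theorem}[\cite{ZZ,MW}; see also \cite{HM}]\label{cubic}
Let $a>0$. There are constants $m_\ep=O(\log1/\ep)$ such that, when $F=aH$ and $C_\ep=m_\ep$, for all admissible initial data and all $T<\infty$, $\phi_\ep$ converges on $[0,T]$ to a measurable function $\Phi$ of $\xi$. This is the solution of (\ref{phi4}) constructed in \cite{H}.
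\end{theorem}

Zhu and Zhu \cite{ZZ} prove that the trigonometric interpolant of $\phi_\ep$ converges in probability in $C^{-z}$, $1/2<z<2/3$, locally uniformly in time before $\Phi$ explodes. (Their normalization of the torus and of $a$ plays no role.) Mourrat and Weber \cite{MW} show that $\Phi$ does not explode. By Bernstein's inequalities the $C^{-z}$ norm of the interpolant dominates $\|\cdot\|_{\ep,z}$, and is dominated by $\|\cdot\|_{\ep,z'}$ for $z'<z$. This gives the form stated here. Theorem \ref{cubic} is all that we use from the theory of singular equations. The space--time distribution $[\Phi^3]$ is defined by (\ref{phi4}).

The hypotheses of Theorem \ref{main} are easy to meet. If $f$ is odd and reflection invariant and $a_3(f)\ne0$, then one of $\pm f$ satisfies them. This includes the majority rule $F(\vf)=-{\rm sgn}\sum_{|e|=1}\vf(e)$, which is discontinuous and gives an irreversible dynamics. See Section \ref{sec-ex}.

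The proof also gives an expansion for all odd local functions of the interacting field.

\begin{corollary}\label{cor}
Under the hypotheses of Theorem \ref{main} let $f$ be an odd local function. There are constants $k_\ep=a_1(f)+O(\ep\log1/\ep)$ such that
\begin{equation}\label{expansion}
f(u_{t/\ep^2})(x/\ep)=\ep^{1/2}k_\ep\,\phi_\ep+\ep^{3/2}\Bigl(a_3(f)[\Phi^3]+d(f)\cdot\nabla\Phi\Bigr)+o(\ep^{3/2})
\end{equation}
in probability, when tested against any $\psi\in C_c^\infty((0,T)\times\T^3)$.
\end{corollary}

The best previous regularity for convergence to $\Phi^4_3$ that we know of is due to Kong and Zhao \cite{KZ}. They treat odd functions $F$ of the value of the field at one point, of class $C^{3+\beta}$ with $\beta>0$. They explain that three derivatives is the threshold for the existing approach, and that new ideas are needed to go below it. Theorem \ref{main} requires no regularity. It also allows $F$ to depend on several sites in an arbitrary way.

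\begin{remark}{\rm
The models in \cite{KZ} are in the continuum, with noise that is smooth in space and time. Ours is on a lattice, with noise that is white in time, and we use this. Thus Theorem \ref{main} does not formally contain their result. We do not treat infinite volume, functions $F$ that are not odd, or the convergence of invariant measures.}
\end{remark}

\subsection{Motivation}

Let $G$ be a Gaussian process with stationary increments and increments variance $\sigma^2$, and let $G'$ be its generalized derivative. Under regularity conditions on $\sigma^2$, which include the local integrability of $((\sigma^2)'')^{j_0}$, Marcus and Rosen \cite{MR} show that
\begin{align}
&\int_0^1f\Bigl(\frac{G(x+h)-G(x)}{\sigma(h)}\Bigr)dx\label{MRexp}\\
&\qquad=\sum_{j=0}^{j_0}\Bigl(\frac h{\sigma(h)}\Bigr)^j\frac{E(H_j(\eta)f(\eta))}{\sqrt{j!}}:\!(G')^j\!:(I_{[0,1]})+o\Bigl(\frac h{\sigma(h)}\Bigr)^{j_0}\nonumber
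\end{align}
in $L^2$. Here $\eta$ is standard normal and the $H_j$ are the normalized Hermite polynomials. This holds for every $f$ with $Ef^2(\eta)<\infty$. Smoothness of $f$ is irrelevant, because the limit sees only a few Gaussian averages of $f$.

Expansions of this type, which go back to Dobrushin and Major \cite{DM} and Taqqu \cite{T}, are the linear part of the renormalization group explanation of universality. The nonlinear part asks whether the reduction to finitely many Wick powers survives when the function acts on the field of which it is a function. Then the field is not Gaussian, and in general its law is not known. Theorem \ref{main} and (\ref{expansion}) show that the reduction survives for the $\Phi^4_3$ model, with no more smoothness than in (\ref{MRexp}).

The usual approach writes $u$ as a Gaussian field plus a small remainder and takes a Taylor expansion of $F$. We differentiate only Gaussian averages of $F$. Write $F$ as a linear term, plus $aH$, plus a remainder $G$. It\^o's formula expresses $G(u)$ as a martingale, a small Gaussian average, and $\ep$ times a product of two local functions. A second application shows that such products act as a change of mass. This allows us to change $u$ slightly, so that it solves the {\em cubic} equation with an error that is small in the supremum norm. The comparison principle for the cubic equation then traps $u$ between two solutions with forcing that is constant in space. By the Cameron--Martin theorem both converge to $\Phi$. The same trap supplies the a priori bound on $u$ that the argument needs.

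\medskip
Section \ref{sec-av} gives bounds on Gaussian averages of local functions, and Section \ref{sec-prod} does the same for products. In Section \ref{sec-exp} we use them to expand functions of the solution. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec-comp}. Section \ref{sec-ex} contains examples.

\medskip
The study of weak universality for singular equations by pathwise methods began with Hairer and Quastel \cite{HQ}, for the KPZ equation. For $\Phi^4_3$, Hairer and Xu \cite{HX} treat polynomials, and Furlan and Gubinelli \cite{FG} treat functions with about nine derivatives, not necessarily odd. Other noises and smoothing operators are considered in \cite{SX,EX,GT}. Duch \cite{D} treats polynomial models throughout the subcritical regime, and Grazieschi, Matetski and Weber \cite{GMW} treat the Ising--Kac model. For KPZ, Lipschitz nonlinearities are reached in \cite{GP,Y} by using an explicit invariant measure, which is not available here. That irreversible models with a sign symmetry should have the critical behavior of the Ising model was predicted by Grinstein, Jayaprakash and He \cite{GJH}. Theorem \ref{main} is a weak coupling form of this prediction.

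Several of our tools are borrowed. The use of a backward equation to regularize a measurable drift is the It\^o--Tanaka trick; see \cite{FGP}. Lemma \ref{lem-G} is a Boltzmann--Gibbs principle in the sense of Brox and Rost \cite{BR}. Combining correctors with a comparison principle is the idea of Evans's perturbed test function method \cite{E}. The weights in (\ref{norm}) are the usual power counting of the renormalization group.

\section{Gaussian averages of local functions}\label{sec-av}

We identify functions on $\La$ with periodic functions on $\Z^3$, and always take $\ep$ small. Set
\begin{equation}\label{scales}
\th_s=(1+s)^{-1/4},\quad\om_s=(s\wedge1)^{-1/2},\quad S_1=\ep^{-4/5},\quad S_2=\ep^{-1},\quad S_3=\ep^{-5/4}.
\end{equation}
In this section and the next, time parameters are at most $10S_3$, which is much less than $N^2$. Constants $C$ do not depend on $\ep$ or on these parameters.

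Let $P_s=e^{s\De}$, let $p_s$ be its kernel on $\Z^3$ and let $p_s^\La$ be the periodization of $p_s$. For finite differences $\nabla^j$ of order $j$ we have the standard estimates
\begin{equation}\label{heat}
\sum_z(1+\th_s^2|z|)^k|\nabla^jp_s(z)|\le C\th_s^{2j},\qquad
\|\nabla^jp_s\|_\infty+\|\nabla^jp^\La_s\|_\infty\le C\th_s^{6+2j}.
\end{equation}
Let $\zeta_s$ be a mean zero Gaussian field on $\La$ with covariance $\int_0^sp^\La_{2r}(x-y)\,dr$. The spectrum of $\De$ lies in $[-12,0]$. Therefore, as an operator,
\begin{equation}\label{nondeg}
{\rm Cov}(\zeta_s)\ge C^{-1}(s\wedge1)I .
\end{equation}
Also $\zeta_{s+r}$ has the law of $\zeta_s+P_s\zeta'_r$, where $\zeta'$ is an independent copy of $\zeta$. The semigroup of the linear equation is
\[
\cS_s\Xi(u)=E\,\Xi(P_su+\zeta_s).
\]
For a local function, $\cS_sf(u)(x)=f_s((P_su)_{x+Q})$, where $f_s(\vf)=Ef(\vf+(\zeta_s)_Q)$.

Write $\vf\in\R^Q$ as $\vf(y)=p+\ell\cdot y+\vf''(y)$, with $p=\vf(0)$ and $\ell_i=\vf(e_i)-\vf(0)$. The entries of $\vf''$ are bounded sums of second differences of $\vf$. Define
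\begin{equation}\label{norm}
|\vf|_s=\th_s^{-1}|p|+\th_s^{-3}|\ell|+\th_s^{-5}|\vf''| .
\end{equation}
Then
\begin{equation}\label{mono}
|\vf|\le C\th_s|\vf|_s,\qquad|\vf|_r\le(\th_s/\th_r)|\vf|_s\quad\mbox{for }r\le s .
\end{equation}

We use the symbol $\cA_sq(x)$ for an average $\sum_y\mu(y)|P_{s/2}q(x+y)|$. The probability measure $\mu$ may change from line to line and may depend on the parameters, but not on $x$, $q$ or $u$. By (\ref{heat}), for every $k$,
\begin{equation}\label{smooth}
|(P_sq)_{x+Q}|_s\le C\th_s^{-1}\cA_sq(x),\qquad E|(P_s\zeta_r)_{x+Q}|_s^k\le C .
\end{equation}
The size of a configuration is measured by
\begin{equation}\label{gauge}
\cN(u)=\sup_{0\le s\le N^2}\th_s^{-1}\|P_su\|_\infty .
\end{equation}
If $\cN(u)\le L$ then $\cA_su\le CL\th_s$, and consequently $|(P_su)_{x+Q}|_s\le CL$.

A smooth function $h$ on $\R^Q$ has {\em size $M$ at scale $s$} if, for every $k\ge0$,
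\begin{equation}\label{size}
|D^kh(\vf)[q_1,\dots,q_k]|\le C_kM(1+|\vf|_s)^{C_k}\prod_{i=1}^k|q_i|_s .
\end{equation}
An odd local function $f$ has {\em order 3} if $a_1(f)=0$. It has {\em order 5} if, in addition, $a_3(f)=0$ and $d(f)=0$.

\begin{lemma}\label{lem-size}
Let $f$ have order $n\in\{3,5\}$. For $1\le s\le r$ the function $f_r$ has size $\th_s^n$ at scale $s$. For $s\le1$,
\begin{equation}\label{small}
|D^kf_s(\vf)|\le C\om_s^k(1+|\vf|)^C .
\end{equation}
Consequently, if $L\ge2$ and $\cN(u)\le L$, then for all $s>0$
\begin{equation}\label{one}
|\cS_sf(u)|\le L^C\th_s^n,\qquad|D\cS_sf(u)[q]|\le L^C\om_s\th_s^{n-1}\cA_sq .
\end{equation}
\end{lemma}

\Proof Let $f(\Sigma,\vf)$ be the average of $f(\vf+\cdot)$ under the mean zero Gaussian law with covariance $\Sigma$. On compact sets of strictly positive definite matrices it is smooth in $(\Sigma,\vf)$, with derivatives of polynomial growth in $\vf$. Differentiating the Gaussian density and using (\ref{nondeg}) gives (\ref{small}).

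Take $r=s$. We may assume that $s$ exceeds a large constant, since otherwise $\th_s$ is comparable to 1. Let $\Sigma_s$ and $\Sigma_\infty$ be the covariances of $(\zeta_s)_Q$ and $\Psi_Q$. The $(y,y')$ entry of $\Sigma_\infty-\Sigma_s$ is $\int_s^\infty p_{2v}(y-y')\,dv$, up to a periodization error that is smaller than any power of $\ep$. By (\ref{heat}),
\begin{equation}\label{cov}
\Sigma_s=\Sigma_\infty+\th_s^2\sigma\,\one\otimes\one+\th_s^4\Sigma',\qquad|\sigma|+|\Sigma'|\le C .
\end{equation}
For $0\le\vartheta\le\th_s$ consider
\[
h(\vartheta)=f\bigl(\Sigma_\infty+\vartheta^2\sigma\,\one\otimes\one+\vartheta^4\Sigma',\ \vartheta p\one+\vartheta^3\ell\cdot y+\vartheta^5\vf''\bigr).
\]
This extends to an odd function of $\vartheta$. Differentiating in $\Sigma$ along $\one\otimes\one$ is the same as taking half the second derivative in $\vf$ along $\one$. Hence
\[
h'(0)=a_1(f)p,\qquad\tfrac16h'''(0)=a_3(f)(p^3+3\sigma p)+d(f)\cdot\ell .
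\]
Thus $h$ vanishes to order $n$ at zero, for all $(p,\ell,\vf'')$. By Taylor's formula, $h(\th_s)$ and its derivatives in $(p,\ell,\vf'')$ are bounded by $C\th_s^n$ times a polynomial in $(p,\ell,\vf'')$. In view of (\ref{norm}), this is (\ref{size}).

For $r>s$ use $f_r=Ef_s(\cdot+(P_s\zeta_{r-s})_Q)$ and the second bound in (\ref{smooth}). The first bound in (\ref{smooth}) now gives (\ref{one}).\qed

\section{Products of local functions}\label{sec-prod}

Let $A$ and $B$ be odd local functions whose orders $(n_A,n_B)$ are $(5,3)$ or $(3,5)$. For $0<s,r\le S_1$ define the fields
\begin{equation}\label{Pi}
\Pi_s(u)=D\cS_sA(u)[B(u)],\qquad\Pi_{s,r}=\cS_r\Pi_s .
\end{equation}
We show that $\Pi_{s,r}$ is nearly linear in $u$ when $r$ is large. By translation invariance it is enough to work at $x=0$. We fix $s$ and often omit it from the notation.

For $z\in\Z^3$ let
\[
K_z(\vf)=DA_s(\vf)[(p_s(\cdot-z))_Q],\qquad\pi(z)=\th_s|(p_s(\cdot-z))_Q|_s .
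\]
By (\ref{heat}),
\begin{equation}\label{pisum}
\sum_z\pi(z)(1+\th_s^2|z|)\le C .
\end{equation}
We have $\Pi_{s,r}(u)(0)=\Theta_r(P_ru)$, where $\Theta_r=\sum_z\Theta_{r,z}$ and
\[
\Theta_{r,z}(\vf)=E\Bigl(K_z\bigl((P_s(\vf+\zeta_r))_Q\bigr)\,B\bigl((\vf+\zeta_r)_{z+Q}\bigr)\Bigr),\qquad\vf\in\R^\La .
\]
Each $\Theta_{r,z}$ is odd. On $\R^\La$ we use the seminorm
\[
\|q\|_{r,z}=\begin{cases}|(P_sq)_Q|_s+|q_{z+Q}|_{s\wedge r},&s>1,\\[2pt]
\max_{Q\cup(z+Q)}P_1|q|,&s\le1.\end{cases}
\]
It does not depend on $r$ when $r\ge s$.

\begin{lemma}\label{lem-two}
For $0\le k\le3$,
\[
|D^k\Theta_{r,z}(\vf)[q_1,\dots,q_k]|\le C\pi(z)\,\om_s\om_r^k\,\th_s^2\th_{s\wedge r}^5\,(1+\|\vf\|_{r,z})^C\prod_{i=1}^k\|q_i\|_{r,z}.
\]
\end{lemma}

\Proof All bounds in this proof carry a factor $(1+\|\vf\|_{r,z})^C$, which we omit.

Suppose that $s\le1$, and let $Q'$ be the image of $Q\cup(z+Q)$ in $\La$. By (\ref{small}), $|D^jK_z|\le C\pi(z)\om_s^{j+1}$. Split each $q_i$ into its parts on $Q'$ and off $Q'$.

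By (\ref{nondeg}), $\zeta_r$ is the sum of an i.i.d.\ Gaussian field, of variance comparable to $r\wedge1$, and an independent field. A derivative in a direction supported on $Q'$ can be put on the density of the i.i.d.\ variables at the sites of $Q'$. It costs a factor $C\om_r\max_{Q'}|q_i|\le C\om_r\|q_i\|_{r,z}$.

A derivative in a direction supported off $Q'$ acts only on $K_z$. Since $p_s(y)\le Cs\,p_1(y)$ for $y\ne0$, it costs a factor $C\om_ss\|q_i\|_{r,z}\le C\|q_i\|_{r,z}$. This proves the lemma for $s\le1$.

Now let $s>1$. By Lemma \ref{lem-size}, $K_z$ has size $M=\pi(z)\th_s^{n_A-1}$ at scale $s$. Let $N_1=(P_s\zeta_r)_Q$ and $N_2=(\zeta_r)_{z+Q}$. Their cross covariance is
\[
c(y,y')=\int_0^rp^\La_{s+2v}(y-y'-z)\,dv .
\]
By (\ref{heat}), $|\nabla_y^i\nabla_{y'}^jc|\le C(r\wedge1)\th_s^{2+2i+2j}$. In the coordinates used in (\ref{norm}) this says that $c$ is a sum of boundedly many terms $h_l\otimes h_l'$, with
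\begin{equation}\label{tensor}
|h_l|_s\le C,\qquad|h'_l|_s\le C(r\wedge1).
\end{equation}
For $0\le\vartheta\le1$ let $\Gamma_\vartheta(\vf_1,\vf_2)=E(K_z(\vf_1+N_1)B(\vf_2+N_2))$, computed with the same marginals but with cross covariance $\vartheta c$. Then $\Theta_{r,z}(\vf)=\Gamma_1((P_s\vf)_Q,\vf_{z+Q})$.

Write $N_1=\beta N_2+N'$ with $N'$ independent of $N_2$. Here $\beta=\vartheta c\,\Sigma_r^{-1}$, so that $|\beta v|_s\le C|v|$ by (\ref{nondeg}) and (\ref{tensor}). Also $|N'|_s$ has bounded moments. If $g$ is the density of $N_2$,
\[
\Gamma_\vartheta(\vf_1,\vf_2)=\int EK_z(\vf_1+N'+\beta(v-\vf_2))\,B(v)\,g(v-\vf_2)\,dv .
\]
This formula gives the following crude bound. The function $\Gamma_\vartheta$ is at most $CM$; each derivative in $\vf_1$ in a direction $q$ costs $C|q|_s$; and each derivative in $\vf_2$ costs $C\om_r|q|$. For $r\le1$ this is what we need.

For $r>1$ we expand $\Gamma_1$ about $\vartheta=0$ to order $n_B$, using the Gaussian interpolation formula
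\[
\partial_\vartheta\Gamma_\vartheta=\sum_lD_{\vf_1}D_{\vf_2}\Gamma_\vartheta[h_l,h'_l].
\]
The function $\Gamma_0$ is the product of $EK_z(\vf_1+N_1)$, which has size $M$ at scale $s$, and $B_r(\vf_2)$, which has size $\th_{s\wedge r}^{n_B}$ at scale $s\wedge r$. By (\ref{tensor}) and (\ref{mono}), the Taylor polynomial and its derivatives are bounded by $CM\th_{s\wedge r}^{n_B}\prod\|q_i\|_{r,z}$.

The remainder contains $n_B$ derivatives in directions $h'_l$, and $|h'_l|\le C\th_s$. By the crude bound, it and its derivatives are at most $CM\th_s^{n_B}\prod\|q_i\|_{r,z}$. Finally, $\th_s^{n_A-1}\th_{s\wedge r}^{n_B}\le\th_s^2\th_{s\wedge r}^5$ for both choices of the orders.\qed

Set
\begin{equation}\label{gamma}
\gamma_s=D\Theta_{S_1}(0)[\one],\qquad c(A,B)=\int_0^{S_1}\gamma_s\,ds .
\end{equation}
Since $\|\one\|_{S_1,z}\le C\th_s^{-1}$, Lemma \ref{lem-two} gives
\begin{equation}\label{gammabd}
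|\gamma_s|\le C\om_s\th_s^6 .
\end{equation}
In particular $c(A,B)$ is bounded in $\ep$. Let
\[
\wt\Pi_{s,r}(u)=\Pi_{s,r}(u)-\gamma_sP_{s+r}u,\qquad M_{s,r}=\om_s\om_r\th_s^2\th_r^3\th_{s\wedge r}^2 .
\]
Integrating separately over $r\le s$ and $r>s$, we see that
\begin{equation}\label{Mint}
\int_0^{S_1}\!\!\int_0^{S_1}M_{s,r}\,dr\,ds\le CS_1^{1/2}=C\ep^{-2/5}.
\end{equation}

\begin{lemma}\label{lem-lin}
If $L\ge2$ and $\cN(u)\le L$, then
\begin{align}
|D\wt\Pi_{s,r}(u)[q]|&\le L^CM_{s,r}\bigl(\th_s^{-1}\cA_sq+\th_r^{-1}\cA_rq\bigr),\label{Dtil}\\
|\wt\Pi_{s,S_1}(u)|&\le L^C\om_s\th_s^4\,\ep^{3/5}.\label{til}
\end{align}
\end{lemma}

\Proof Let $r\le s\vee1$. By (\ref{smooth}), $\|P_ru\|_{r,z}\le CL$ and
\[
\|P_rq\|_{r,z}\le C\bigl(\th_s^{-1}\cA_sq(0)+\th_r^{-1}\cA_rq(0)\bigr).
\]
Thus (\ref{Dtil}) follows from Lemma \ref{lem-two}, (\ref{pisum}) and (\ref{gammabd}).

Let $r>s\vee1$, and write $\|\cdot\|_z$ for the seminorm. By (\ref{mono}) and (\ref{smooth}),
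\[
\|P_rq\|_z\le C\th_s^{-1}\cA_rq(0),\qquad\|P_ru\|_z\le CL\th_r/\th_s,
\]
and all $L^k$ norms of $\|P_r\zeta_{S_1-r}\|_z$ are $O(\th_r/\th_s)$. Since $\Theta_{r,z}$ is odd, $D^2\Theta_{r,z}(0)=0$. So Lemma \ref{lem-two} with $k=3$ gives
\[
\bigl|(D\Theta_{r,z}(\vf)-D\Theta_{r,z}(0))[P_rq]\bigr|\le C\pi(z)\om_s\th_s^6(1+\|\vf\|_z)^C\|\vf\|_z^2\,\cA_rq(0).
\]
We apply this with $\vf=P_ru$, and also with $\vf=P_r\zeta_{S_1-r}$, noting that
\[
D\Theta_{S_1,z}(0)=ED\Theta_{r,z}(P_r\zeta_{S_1-r}).
\]
After summing over $z$ we obtain
\begin{equation}\label{step1}
\bigl|(D\Theta_r(P_ru)-D\Theta_{S_1}(0))[P_rq]\bigr|\le L^C\om_s\th_s^4\th_r^2\cA_rq(0).
\end{equation}

It remains to bound
\[
D\Theta_{S_1}(0)[P_rq]-\gamma_sP_{s+r}q(0)=D\Theta_{S_1}(0)[\wt q\,],\qquad\wt q=P_rq-P_{s+r}q(0)\one .
\]
We have $\wt q(z)=\sum_yp_s(y)(P_rq(z)-P_rq(y))$, and $|\nabla^jP_rq|\le C\th_r^{2j}\cA_rq$. Summing differences along lattice paths gives
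\[
\|\wt q\,\|_z\le C(1+\th_s^2|z|)\,\th_s^{-3}\th_r^2\,\cA_rq(0).
\]
By Lemma \ref{lem-two} and (\ref{pisum}), $D\Theta_{S_1}(0)[\wt q\,]$ is also bounded by the right-hand side of (\ref{step1}). Thus
\begin{equation}\label{step2}
|D\wt\Pi_{s,r}(u)[q]|\le L^C\om_s\th_s^4\th_r^2\cA_rq,
\end{equation}
which implies (\ref{Dtil}). For (\ref{til}), write $\wt\Pi_{s,S_1}(u)=\int_0^1D\wt\Pi_{s,S_1}(vu)[u]\,dv$, and use (\ref{step2}) and $\th_{S_1}^3\le\ep^{3/5}$.\qed

\section{$L^p$ asymptotic expansion}\label{sec-exp}

By (\ref{Cep}) the linear term $a_1(F)\vf(0)$ cancels in (\ref{model}). We therefore assume that $a_1(F)=0$. Then $F=aH+G$, where $F$ and $H$ have order 3 and, by (\ref{drift}), $G$ has order 5. We take
\begin{equation}\label{cdef}
c_1=c(G,F),\qquad c_2=c(H,G),\qquad c_\ep=c_1+ac_2 .
\end{equation}
The equation becomes
\begin{equation}\label{eqV}
du_t=(\De u_t+\ep V_t)\,dt+dW_t,\qquad V_t=-F(u_t)+\ep(m_\ep-c_\ep)u_t .
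\end{equation}
Let $L=\ep^{-\kappa}$, where $\kappa>0$ will be chosen small, and set
\[
\tau=\inf\{t:\cN(u_t)\ge L\}\wedge T\ep^{-2}.
\]
This time precedes explosion. By (\ref{resc}), for $z>1/2$,
\begin{equation}\label{compare}
\cN(u_t)\le\ep^{1/2-z}\|\phi_\ep(\ep^2t)\|_{\ep,z}.
\end{equation}
In particular $\cN(u_0)<L$. On $[0,\tau]$ we have $|V|\le L^C$.

For a random variable $X$ determined by the process up to time $t$, we write $X=O_*(M)$ if
\[
\|X1_{\{t\le\tau\}}\|_{L^p}\le C_pL^CM\qquad\mbox{for all }p<\infty,
\]
where the exponent $C$ depends on neither $p$ nor $\kappa$. For fields, such bounds are uniform in space and time. Powers of $\log1/\ep$ are absorbed in $L^C$.

Test functions $w$ are deterministic, bounded and supported in a set $[0,t]\times\La$. We write $(w,X)=\int\sum_xw(t',x)X_{t'}(x)\,dt'$, and regard this as determined at time $t$. Let $\|w\|_1$ and $\|w\|_2$ be the norms with respect to Lebesgue measure times counting measure, and set
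\[
[w]=\sup_{s\le S_1}\th_s^{-1}\bigl\|P_{s/2}|w|\bigr\|_2,\qquad\|w\|_{\rm in}=\sup_{t'\le2S_3}\sum_x|w(t',x)| .
\]
Note that $[w]\le C\ep^{-1/5}\|w\|_2$.

Let $\Xi$ be a Borel function of polynomial growth on $\R^\La$. For $r>0$, $\cS_r\Xi$ is smooth and solves the backward equation of the linear dynamics. By It\^o's formula, for $\sigma\le t$, on $\{t\le\tau\}$,
\begin{equation}\label{ito}
\Xi(u_t)=\cS_\sigma\Xi(u_{t-\sigma})+\int_{t-\sigma}^tD\cS_{t-t'}\Xi(u_{t'})\bigl[dW_{t'}+\ep V_{t'}\,dt'\bigr].
\end{equation}
More precisely, we stop the integral at $t-\delta$, so that the left-hand side is $\cS_\delta\Xi(u_{t-\delta})$, and all our estimates are uniform in $\delta$. As $\delta\to0$ this converges to $\Xi(u_t)$ almost surely on $\{t\le\tau\}$. For the linear dynamics this is the martingale convergence theorem, and Girsanov's theorem transfers it to $u$. Dominated convergence then allows us to let $\delta\to0$ in each estimate.

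\begin{lemma}\label{lem-mart}
Let $M_t=\int_0^t{\mathcal T}_{t,t-t'}\,dW_{t'}$, where ${\mathcal T}_{t,r}$ is a linear operator on $\R^\La$ determined at time $t-r$. Suppose that
\[
|{\mathcal T}_{t,r}q(x)|\le X_{t,r}(x)\,\cA_{\sigma(r)}q(x),\qquad X_{t,r}(x)=O_*(k(r)).
\]
Then
\[
(w,M)=O_*\Bigl(\int k(r)\bigl\|P_{\sigma(r)/2}|w|\bigr\|_2\,dr\Bigr).
\]
If the bound on ${\mathcal T}_{t,r}$ is a sum of two such terms, the estimates add.
\end{lemma}

\Proof We may insert $1_{\{t'\le\tau\}}$ in the stochastic integral. By the stochastic Fubini theorem, $(w,M)$ is then an It\^o integral with integrand
\[
1_{\{t'\le\tau\}}\int{\mathcal T}^*_{t'+r,r}w(t'+r,\cdot)\,dr .
\]
Taking $q$ to be a point mass, we see that the $L^p$ norm of this integrand at the site $y$ is at most
\[
C_pL^C\int k(r)\bigl(\mu*P_{\sigma(r)/2}|w(t'+r,\cdot)|\bigr)(y)\,dr,
\]
where the $\mu$ are probability measures. Now use the Burkholder--Davis--Gundy and Minkowski inequalities.\qed

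\begin{lemma}\label{lem-V}
For $t\ge S_1$ and all $s\ge0$, $P_sV_t=O_*(\th_{s\wedge S_1}^3)$.
\end{lemma}

\Proof It suffices to take $1\le s\le S_1$. The second term in $V$ contributes $O_*(\ep)$, which is small enough. Apply (\ref{ito}) to $F$, with $\sigma=s$, and then apply $P_s$. By (\ref{one}) the first term is $O_*(\th_s^3)$. The drift is
\[
O_*\Bigl(\ep\int_0^s\om_r\th_r^2\,dr\Bigr)=O_*(\ep s^{1/2})=O_*(\th_s^3),
\]
because $s^{5/4}\le1/\ep$. Let $v=p_s^\La(x-\cdot)$, so that $\|v\|_{\ell^2}\le C\th_s^3$. The part of the martingale with $t-t'\ge1$ has quadratic variation at most $L^C\|v\|_{\ell^2}^2\int_1^s\th_r^4\,dr$. Hence it is $O_*(\th_s^3)$.

The last unit of time needs a different argument, since $\om_r^2$ is not integrable. Let $M^y$ be the martingale in (\ref{ito}) for $F(u)(y)$, started at time $t-1$ and stopped at $\tau$. By It\^o's formula and (\ref{one}), $|M^y|\le L^C$. Therefore all $L^p$ norms of $\langle M^y\rangle$ are at most $C_pL^C$.

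With $r=t-t'$, let $b^y=DF_r((P_ru_{t'})_{y+Q})\in\R^Q$. For $r\le1$ the operator $P_r$ is a contraction of $\ell^2$ with a bounded inverse. Thus $d\langle M^y\rangle\ge C^{-1}|b^y|^2dt'$. Each site lies in $|Q|$ translates of $Q$, and so
\[
d\Bigl\langle\sum_yv(y)M^y\Bigr\rangle\le|Q|\sum_yv(y)^2|b^y|^2\,dt'\le C\sum_yv(y)^2\,d\langle M^y\rangle .
\]
It follows that $\sum_yv(y)M^y=O_*(\|v\|_{\ell^2})=O_*(\th_s^3)$.\qed

The next lemma shows that products act as a change of mass.

\begin{lemma}\label{lem-prod}
Let $A$, $B$ and $\Pi_s$ be as in Section \ref{sec-prod}, and set
\[
Z_t=\int_0^{S_1}\Pi_s(u_{t-s})\,ds-c(A,B)u_t .
\]
If $w$ vanishes before time $3S_1$, then $(w,Z)=O_*(\ep^{-2/5}[w]+\ep^{3/5}\|w\|_1)$.
\end{lemma}

\Proof Apply (\ref{ito}) to $\Xi(u)=\Pi_s(u)-\gamma_sP_su$, at time $t-s$ and with $\sigma=S_1$. Note that $\cS_r\Xi=\wt\Pi_{s,r}$. Integrate over $s$.

By (\ref{til}), the first term is $O_*(\ep^{3/5})$. By (\ref{Dtil}), (\ref{Mint}) and Lemma \ref{lem-mart}, the martingale contributes $O_*(\ep^{-2/5}[w])$. All the times involved are at least $S_1$. Therefore Lemma \ref{lem-V} gives $\th_v^{-1}\cA_vV=O_*(1)$ for $v\le S_1$, and the drift is $O_*(\ep\cdot\ep^{-2/5})$.

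What is left of $Z_t$ is
\[
\int_0^{S_1}\gamma_s(P_su_{t-s}-u_t)\,ds=-\int_0^{S_1}\gamma_s\int_{t-s}^tP_{t-t'}(dW_{t'}+\ep V_{t'}\,dt')\,ds .
\]
By Lemmas \ref{lem-mart} and \ref{lem-V}, this contributes $O_*([w]+\ep\|w\|_1)$ multiplied by $\int_0^{S_1}|\gamma_s|\int_0^s\th_r\,dr\,ds$. By (\ref{gammabd}) the last integral is at most $C\ep^{-1/5}$.\qed

\begin{lemma}\label{lem-G}
Let $X_1=G(u)+\ep c_1u$. For every test function $w$,
\begin{equation}\label{BG}
(w,X_1)=O_*\bigl(\|w\|_2+\ep^{25/16}\|w\|_1+\|w\|_{\rm in}\bigr).
\end{equation}
The same holds for any local function $G'$ of order 5 in place of $G$, with $c(G',F)$ in place of $c_1$.
\end{lemma}

\Proof Apply (\ref{ito}) to $G$, with $\sigma=t\wedge S_3$. By (\ref{one}) the first term is at most $L^C(\ep^{25/16}+\th_t^51_{\{t\le S_3\}})$, and $\th_t^5$ is integrable. By Lemma \ref{lem-mart} the martingale contributes $O_*(\|w\|_2)$, because $\int_0^{S_3}\om_s\th_s^4\,ds\le C\log1/\ep$. The remaining terms are
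\begin{equation}\label{rem}
\ep\int_0^\sigma D\cS_sG(u_{t-s})[V_{t-s}]\,ds+\ep c_1u_t .
\end{equation}
They are always $O_*(\ep)$. Thus the times $t<3S_1$ contribute $O_*(\ep S_1\|w\|_{\rm in})$, and $\ep S_1\le1$.

For $t\ge3S_1$ we split the integral into three parts.

On $s\le S_1$, the second term in $V$ gives $O_*(\ep^2)$. The first term, together with $\ep c_1u_t$, gives $-\ep Z_t$ for the pair $(G,F)$. By Lemma \ref{lem-prod} this contributes $O_*(\ep^{2/5}\|w\|_2+\ep^{8/5}\|w\|_1)$.

On $s>S_1$, $t-s\ge S_1$, Lemma \ref{lem-V} gives $\cA_sV_{t-s}=O_*(\ep^{3/5})$. This part of (\ref{rem}) is $O_*(\ep^{8/5})$.

The part $s>S_1$, $t-s<S_1$ occurs only for $t\le2S_3$. Its integral over $t$ is at most $L^C\ep S_1\int_0^{S_3}\th_s^4\,ds$. So it contributes $O_*(\|w\|_{\rm in})$.

Since $8/5>25/16$ we get (\ref{BG}). The only property of $G$ that we used is its order.\qed

We now define the correctors. Let $\chi:\R_+\to[0,1]$ be smooth, equal to 1 on $[0,1]$ and equal to 0 on $[2,\infty)$. For a field $X$ set
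\[
{\mathcal K}_SX(t)=\int_0^t\chi\Bigl(\frac sS\Bigr)P_sX_{t-s}\,ds,\qquad
{\mathcal R}_SX(t)=-\frac1S\int_0^t\chi'\Bigl(\frac sS\Bigr)P_sX_{t-s}\,ds .
\]
Then
\begin{equation}\label{param}
(\partial_t-\De){\mathcal K}_SX=X-{\mathcal R}_SX .
\end{equation}
Let
\begin{align*}
X_1&=G(u)+\ep c_1u,&Y_1&={\mathcal K}_{S_3}X_1,&R_1&={\mathcal R}_{S_3}X_1,\\
X_2&=H'(u)Y_1-c_2u,&Y_2&={\mathcal K}_{S_2}X_2,&R_2&={\mathcal R}_{S_2}X_2 .
\end{align*}

\begin{lemma}\label{lem-corr}
Let $\iota_t=1_{\{t\le6S_3\}}$. Then
\begin{align}
Y_1(t)&=O_*(1),&R_1(t)&=O_*(\ep^{25/16}+\ep^{5/4}\iota_t),\label{Y1}\\
Y_2(t)&=O_*(\ep^{-2/5}+\ep^{-4/5}\iota_t),&R_2(t)&=O_*(\ep^{3/5}+\ep^{1/5}\iota_t).\label{Y2}
\end{align}
\end{lemma}

\Proof Each of these quantities is a pairing with a test function made from the heat kernel. We use $\|p^\La_s\|_{\ell^2}^2=p^\La_{2s}(0)\le C\th_s^6$.

For $P_sY_1(t)$, $s\le S_1$, the test function satisfies $\|w\|_2\le C\th_s$, $\|w\|_1\le2S_3$ and $\|w\|_{\rm in}\le1_{\{t\le4S_3\}}$. Since $\ep^{25/16}S_3=\ep^{5/16}\le C\th_s$, Lemma \ref{lem-G} gives
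\begin{equation}\label{PY}
P_sY_1(t)=O_*(\th_s+1_{\{t\le4S_3\}}),\qquad s\le S_1 .
\end{equation}
For $R_1(t)$ we have $\|w\|_2\le CS_3^{-5/4}$, $\|w\|_1\le C$ and $\|w\|_{\rm in}\le CS_3^{-1}1_{\{t\le4S_3\}}$. This proves (\ref{Y1}).

Next let $w$ vanish before time $3S_1$. Set $\lambda=1$ if $w$ vanishes before time $5S_3$, and $\lambda=\ep^{-1/5}$ otherwise. We claim that
\begin{equation}\label{X2}
(w,X_2)=O_*\bigl(\lambda\ep^{-2/5}[w]+\lambda\ep^{3/5}\|w\|_1\bigr).
\end{equation}
By (\ref{PY}), $P_sY_1=O_*(\lambda\th_s)$ at all the times that occur below. Write $U_s(u)=\cS_s(H')(u)$. Then
\[
U_s(u)=3(P_su)^2-3(\nu-E\zeta_s(0)^2),\qquad D\cS_sH(u)[q]=U_s(u)P_sq,
\]
and $|U_s(u)|\le L^C\th_s^2$ by (\ref{cov}). Apply It\^o's formula to $t'\mapsto U_{t-t'}(u_{t'})P_{t-t'}Y_1(t')$. By (\ref{param}), with $s=t-t'$ in the last line,
\begin{align*}
H'(u_t)Y_1(t)={}&U_{S_1}(u_{t-S_1})\,P_{S_1}Y_1(t-S_1)\\
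&+\int_0^{S_1}U_s(u_{t-s})\,P_s\bigl(G(u)+\ep c_1u-R_1\bigr)(t-s)\,ds\\
&+6\int_{t-S_1}^tP_su_{t'}\cdot P_sY_1(t')\cdot P_s(dW_{t'}+\ep V_{t'}\,dt').
\end{align*}
The first line is $O_*(\lambda\th_{S_1}^3)=O_*(\lambda\ep^{3/5})$.

In the second line, the term with $G(u)$, minus $c_2u_t$, is $Z_t$ for the pair $(H,G)$, and Lemma \ref{lem-prod} applies. The other two terms are $O_*(\ep S_1^{1/2})=O_*(\ep^{3/5})$, since $R_1=O_*(\ep)$.

In the third line the drift is $O_*(\lambda\ep\int_0^{S_1}\th_s^2\,ds)=O_*(\lambda\ep^{3/5})$. By Lemma \ref{lem-mart} the martingale contributes $O_*(\lambda[w]\int_0^{S_1}\th_s^3\,ds)=O_*(\lambda\ep^{-1/5}[w])$. This proves (\ref{X2}).

For $Y_2(t)$ the test function satisfies $[w]\le C$ and $\|w\|_1\le2/\ep$. For $R_2(t)$ it satisfies $[w]\le C\ep^{-1/5}S_2^{-5/4}=C\ep^{21/20}$ and $\|w\|_1\le C$. When $t>6S_3$ we can take $\lambda=1$, and (\ref{Y2}) follows.

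When $t\le6S_3$ we use (\ref{X2}), with $\lambda=\ep^{-1/5}$, for the times after $3S_1$. For earlier times we use $X_2=O_*(1)$. They contribute $O_*(S_1)=O_*(\ep^{-4/5})$ to $Y_2$ and $O_*(S_1/S_2)=O_*(\ep^{1/5})$ to $R_2$.\qed

\section{Comparison with the cubic model}\label{sec-comp}

\noindent{\bf Proof of Theorem \ref{main}}\quad Set
\[
J=\ep Y_1-a\ep^2Y_2,\qquad\wh u=u+J .
\]
By (\ref{eqV}), (\ref{param}) and (\ref{cdef}), the term $G(u)$ and the constants $c_1$ and $c_2$ cancel, and
\[
d\wh u=\bigl(\De\wh u-\ep a(H(u)+\ep H'(u)Y_1)+\ep^2m_\ep u-\ep R_1+a\ep^2R_2\bigr)dt+dW .
\]
Since $H(\wh u)=H(u)+H'(u)J+3uJ^2+J^3$, this can be written as
\begin{equation}\label{hat}
d\wh u=\bigl(\De\wh u-\ep aH(\wh u)+\ep^2m_\ep\wh u+{\mathcal E}\bigr)dt+dW,\qquad\wh u_0=u_0,
\end{equation}
where
\[
{\mathcal E}=-\ep R_1+a\ep^2R_2-a^2\ep^3H'(u)Y_2+a\ep(3uJ^2+J^3)-\ep^2m_\ep J .
\]

Choose $\kappa$ so small that $L^2$, and each of the finitely many powers $L^C$ in Lemma \ref{lem-corr}, is at most $\ep^{-1/100}$. On $[0,\tau]$ the fields $Y_i$ and $R_i$ are Lipschitz in time, with a deterministic constant $\ep^{-C}$. Take a time grid that contains $6S_3$ and whose mesh is a high power of $\ep$. Apply Chebyshev's inequality, with $p$ large, at each grid point and each site. We find that, with probability tending to one, the four bounds of Lemma \ref{lem-corr} hold for all $t\le\tau$ and all $x$, with a factor $\ep^{-1/50}$ in place of $O_*$. On this event, for $t\le\tau$,
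\begin{equation}\label{err}
|J|\le\ep^{9/10},\qquad|{\mathcal E}_t|\le g(t):=\ep^{-1/25}\bigl(\ep^{41/16}+\ep^{11/5}1_{\{t\le6S_3\}}\bigr).
\end{equation}

Let $u^\pm$ solve (\ref{hat}) with ${\mathcal E}$ replaced by $\pm g(t)$. The difference $v=u^+-\wh u$ is absolutely continuous in time, vanishes at time zero, and satisfies
\[
\partial_tv=\De v+bv+(g-{\mathcal E})
\]
for some locally bounded field $b$. The off-diagonal entries of $\De$ are nonnegative, so $v\ge0$ on $[0,\tau]$. The same argument applies to $\wh u-u^-$. Let $\phi_\ep^\pm$ be the rescalings (\ref{resc}) of $u^\pm$. Then, with probability tending to one,
\begin{equation}\label{trap}
\phi_\ep^--\ep^{2/5}\le\phi_\ep\le\phi_\ep^++\ep^{2/5}\qquad\mbox{on }[0,\ep^2\tau]\times\ep\La .
\end{equation}

Let $\bar\phi_\ep[\xi]$ be the solution of the cubic model in Theorem \ref{cubic}, regarded as a function of the noise. The projection that defines $\xi_\ep$ fixes functions that are constant in space. Therefore
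\[
\phi^\pm_\ep=\bar\phi_\ep[\xi\pm g_\ep],\qquad g_\ep(t)=\ep^{-5/2}g(t/\ep^2).
\]
By (\ref{err}),
\[
\|g_\ep\|_{L^2([0,T]\times\T^3)}\le C\ep^{-1/25}\bigl(\ep^{1/16}+\ep^{-3/10}(\ep^2S_3)^{1/2}\bigr)=C\ep^{-1/25}\bigl(\ep^{1/16}+\ep^{3/40}\bigr),
\]
which tends to zero. By the Cameron--Martin theorem, the total variation distance between the laws of $\xi\pm g_\ep$ and $\xi$ tends to zero.

This has two consequences. First, (\ref{conv1}) and (\ref{conv2}) hold for $\phi_\ep^\pm$, with $\Phi[\xi\pm g_\ep]$ in place of $\Phi$. Second, for any measurable function $Z$ of the noise with values in $C[0,T]$, we have $Z[\xi\pm g_\ep]\to Z[\xi]$ in probability. The second statement is clear when $Z$ is a continuous function of finitely many coordinates of $\xi$. It extends to all $Z$ by approximation in probability and the total variation bound. Taking $Z=\langle\Phi(\cdot),\psi\rangle$, we see that both $\phi_\ep^+$ and $\phi_\ep^-$ converge on $[0,T]$ to $\Phi=\Phi[\xi]$.

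The heat semigroup preserves order. Hence (\ref{trap}) implies that
\begin{equation}\label{bound}
\sup_{t\le\ep^2\tau}\|\phi_\ep(t)\|_{\ep,z}\le\max_\pm\sup_{t\le T}\|\phi^\pm_\ep(t)\|_{\ep,z}+C\ep^{2/5},
\end{equation}
and the right-hand side is bounded in probability for every $z>1/2$. Take $z=(1+\kappa)/2$ in (\ref{compare}). With probability tending to one, $\cN(u_\tau)<\ep^{-\kappa}=L$. Since $\cN(u_t)$ is continuous, this forces $\tau=T\ep^{-2}$.

Thus, with probability tending to one, there is no explosion and (\ref{trap}) and (\ref{bound}) hold on all of $[0,T]$. Now (\ref{bound}) gives (\ref{conv1}), and (\ref{trap}) gives (\ref{conv2}) for $\psi\ge0$. Every smooth function on $\T^3$ is the difference of two nonnegative smooth functions.\qed

\noindent{\bf Proof of Corollary \ref{cor}}\quad Enlarge $Q$ if necessary. Let $\nabla_i\vf=\frac12(\vf(e_i)-\vf(-e_i))$ and write
\begin{equation}\label{fdec}
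f(\vf)=a_1(f)\vf(0)+d(f)\cdot\nabla\vf+a_3(f)H(\vf(0))+G_f(\vf).
\end{equation}
Then $G_f$ has order 5. Testing against $\psi$ corresponds to $w(t,x)=\ep^5\psi(\ep^2t,\ep x)$, for which $\|w\|_2\le C\ep^{5/2}$, $\|w\|_1\le C$ and $\|w\|_{\rm in}\le C\ep^2$. The proof of Theorem \ref{main} shows that $P(\tau=T\ep^{-2})\to1$ for every small $\kappa$. Since $25/16>3/2$, Lemma \ref{lem-G} gives, after testing,
\begin{equation}\label{Gf}
G_f(u)=-\ep\,c(G_f,F)u+o(\ep^{3/2}),\qquad G(u)=-\ep c_1u+o(\ep^{3/2}).
\end{equation}
The rescaled form of (\ref{eqV}) is
\[
\ep^{-3/2}\bigl(aH(u)+G(u)\bigr)-(m_\ep-c_\ep)\phi_\ep=\De_\ep\phi_\ep+\xi_\ep-\partial_t\phi_\ep .
\]
We move the derivatives to $\psi$, and use Theorem \ref{main} and the bound $|\langle\phi,\psi\rangle_\ep|\le C\|\psi\|_{C^2}\|\phi\|_{\ep,1}$. The right-hand side converges in probability to $\De\Phi+\xi-\partial_t\Phi=a[\Phi^3]$. Therefore
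\[
H(u)=\ep a^{-1}(m_\ep-c_\ep+c_1)u+\ep^{3/2}[\Phi^3]+o(\ep^{3/2}).
\]
Similarly $\ep^{-3/2}\nabla u\to\nabla\Phi$. Substituting these and (\ref{Gf}) in (\ref{fdec}), we get (\ref{expansion}) with
\[
k_\ep=a_1(f)+\ep\Bigl(a_3(f)a^{-1}(m_\ep-c_\ep+c_1)-c(G_f,F)\Bigr).
\]\qed

\section{Majority rules and other examples}\label{sec-ex}

Let $v\in\R^Q$ satisfy $\sum_yv(y)=1$ and $\sum_yv(y)y=0$. Let $h:\R\to\R$ be an odd Borel function of polynomial growth, and set
\begin{equation}\label{ridge}
F(\vf)=h\Bigl(\sum_yv(y)\vf(y)\Bigr),\qquad\nu_v=E\Bigl(\sum_yv(y)\Psi(y)\Bigr)^2 .
\end{equation}
Then $d(F)=a_1(F)\sum_yv(y)y=0$. With $\eta$ standard normal,
\begin{equation}\label{ridgea}
a_1(F)=\frac{E(\eta\,h(\sqrt{\nu_v}\,\eta))}{\nu_v^{1/2}},\qquad
a_3(F)=\frac{E((\eta^3-3\eta)h(\sqrt{\nu_v}\,\eta))}{6\,\nu_v^{3/2}} .
\end{equation}
Theorem \ref{main} applies whenever the last expectation is positive.

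\begin{example}{\rm
Take $v$ to be the point mass at the origin and $h(p)=|p|^\beta\,{\rm sgn}\,p$. Since $E|\eta|^{\beta+3}=(\beta+2)E|\eta|^{\beta+1}$,
\[
a_3(F)=\frac{\beta-1}6\,\nu^{(\beta-3)/2}E|\eta|^{\beta+1}.
\]
Hence the Langevin dynamics for the potential $|p|^{\beta+1}$, with its mass tuned as in (\ref{Cep}), converges to $\Phi^4_3$ for every $\beta>1$. For $\beta<3$ the function $h$ is not three times differentiable. For $0\le\beta<1$ the theorem applies to $-h$.}
\end{example}

\begin{example}{\rm
Let $v$ be uniform on the six neighbors of the origin, and let $h=-{\rm sgn}$. By (\ref{ridgea}),
\[
a_1(F)=-\sqrt{\frac2{\pi\nu_v}},\qquad a=\frac16\sqrt{\frac2\pi}\,\nu_v^{-3/2}>0 .
\]
The model is
\[
du(x)=\Bigl(\De u(x)+\ep\,{\rm sgn}\sum_{|e|=1}u(x+e)-\ep\mu_\ep u(x)\Bigr)dt+dW(x),
\]
with $\mu_\ep=|a_1(F)|+O(\ep\log1/\ep)$. The derivative of $F(u)(x)$ with respect to $u(x+e)$ and the derivative of $F(u)(x+e)$ with respect to $u(x)$ are nonzero measures carried by different hyperplanes. So the drift is not a gradient, and the dynamics is not reversible. By Theorem \ref{main} its scaling limit is nevertheless the $\Phi^4_3$ dynamics, whose drift is formally a gradient.}
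\end{example}

\begin{example}{\rm
Let $F(\vf)=\vf(-2e_1)\vf(0)\vf(2e_1)$. This is odd and reflection invariant, and $a_3(F)=1$. The derivative of the drift at $x$ with respect to $u(x+2e_1)$ takes both signs, so the dynamics does not preserve order. Theorem \ref{main} still applies, because its proof uses the comparison principle only for the cubic equation (\ref{hat}).}
\end{example}

\end{document}
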